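\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ov}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip $#1.-$\ }

\begin{document}

\title{Bounded multipliers and local connectivity for polynomials.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each degree $d$ we find a constant $M$ such that a connected Julia set of a polynomial of degree $d$ is locally connected, provided that all but finitely many cycles have a multiplier of modulus greater than $M$.
Earlier results required growth like $n^{5+\e}$ or $n^{3+\e}$ in the period $n$.
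We also show that a polynomial has infinitely many repelling cycles with multiplier bounded by $M$ if it has a Cremer or Siegel cycle, or is infinitely renormalizable.
The proof combines rescaling limits with a count of critical values.
\end{abstract}

\maketitle

Let $P \in \CC[z]$ have degree $d \ge 2$.
The {\it multiplier} of a cycle of minimal period $n$ is the derivative of $P^n$ at any of its points.
The cycle is {\it attracting} or {\it repelling} if this number has modulus smaller or greater than $1$, respectively, and {\it parabolic} if it is a root of unity.
The remaining cycles, those of Cremer and Siegel, are called {\it irrationally indifferent}.
By a theorem of Fatou only finitely many cycles are not repelling; see \cite{Mi} for this and other classical facts.

We write $K(P)$ for the set of points with bounded orbit and $J(P) = \partial K(P)$ for the {\it Julia set}.
We call $P$ {\it infinitely renormalizable} if infinitely many iterates of $P$ have polynomial-like restrictions, in the sense of \cite{DH}, with connected Julia set and uniformly bounded degree.

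Rivera-Letelier \cite{R-L} proved that a connected $J(P)$ is locally connected if the multipliers of the repelling cycles of period $n$ have modulus at least $Cn^{5+\e}$.
Przytycki \cite{Pr} lowered the exponent to $3+\e$, which is the best bound that we know of.
We show that no growth is needed.

\begin{theorem}\label{main}
For every $d \ge 2$ there is a constant $M(d) > 1$ with the following property.
Let $P \in \CC[z]$ have degree $d$, and suppose that all but finitely many repelling periodic points $p$ satisfy
$$
|(P^n)'(p)| > M(d),
$$
where $n$ is the minimal period of $p$.
Then $J(P)$ is locally connected if it is connected.
Moreover, whether $J(P)$ is connected or not, $P$ has no irrationally indifferent cycle and is not infinitely renormalizable.
\end{theorem}

In particular it suffices that the multipliers tend to infinity, however slowly.
Parabolic cycles are allowed.

Local connectivity will come from a property of pull-backs.
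Take any $R_0 > 0$ such that $|P(z)| \ge 2|z|$ for $|z| \ge R_0$, and put
$$
Y = \{ |z| \le R_0 \} - \operatorname{int} K(P),
$$
so that $P^{-1}(Y) \subset Y$.
Given $\delta > 0$, let $\theta_n$ be the supremum of $\diam E$ over the connected sets $E$ such that $P^n(E) \subset Y$ and $\diam P^n(E) \le \delta$.
We say that $P$ is {\it shrinking} if for every such $R_0$ there is $\delta > 0$ for which $\theta_n \to 0$.
We prove that the polynomials in Theorem \ref{main} are shrinking.

Read as an existence statement, the theorem gives the following.
For Cremer cycles it replaces the bound $n_k^{5+\e}$ of \cite{R-L} by a constant.

\begin{corollary}\label{cor}
Let $P \in \CC[z]$ have degree $d \ge 2$.
Suppose that $P$ has a Cremer or Siegel cycle, or that $P$ is infinitely renormalizable, or that $J(P)$ is connected and not locally connected.
Then $P$ has repelling periodic points $p_k$, of minimal periods $n_k \to \infty$, such that
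$$
|(P^{n_k})'(p_k)| \le M(d).
$$
\end{corollary}

\begin{remark}
Every polynomial satisfies the hypothesis with $1$ in place of $M(d)$, and there are connected Julia sets that are not locally connected.
So the order of growth in Theorem \ref{main} is optimal.
Our constant comes from a compactness argument and is not explicit.
We do not know whether every constant greater than $1$ would give local connectivity.
\end{remark}

\begin{remark}
Kozlovski and van Strien \cite{KvS} proved local connectivity of connected Julia sets of finitely renormalizable polynomials without indifferent cycles, and Gao and Peng \cite{GP} have recently allowed parabolic cycles.
The cases left open by these results are the infinitely renormalizable and the irrationally indifferent ones.
We use neither these results nor puzzles.
\end{remark}

\begin{remark}
Corollary \ref{cor} controls the multipliers of the cycles and not their position.
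Geyer \cite{Ge} has shown that every Cremer cycle of a rational map is a Hausdorff limit of repelling cycles, and the Cremer case of the corollary partly overlaps with his work.
See also \cite{DLZ} for a priori bounds for polynomials with irrationally indifferent cycles.
\end{remark}

\begin{remark}
The theorem of \cite{Pr} also covers boundaries of simply connected immediate attracting basins of rational maps, and \cite{R-L} also proves that the basin of infinity is an integrable domain.
We claim neither of these under our hypothesis.
\end{remark}

\section{Proof of the theorem.}

The statement on local connectivity is reduced to the shrinking property by the following lemma.

\begin{lemma}\label{lc}
If $P$ is shrinking and $J(P)$ is connected, then $J(P)$ is locally connected.
\end{lemma}
\begin{proof}
Let $\HH$ be the upper half plane and let $\psi : \HH \to \CC - K(P)$ be the covering given by the B\"ottcher coordinate, so $\psi(z+1) = \psi(z)$ and $P(\psi(z)) = \psi(dz)$.
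For $t \in \RR$ and $s \ge 0$ put $\gamma_t(s) = \psi(t + id^{-s})$.
Choose $R_0$ so that all these points lie in $Y$, and then $\delta$ so that $\theta_n \to 0$.
Note that $P^m(\gamma_t(s+m)) = \gamma_{d^m t}(s)$.

Let $\nu_n$ be the least integer such that, for every $t$, the interval $[0,n]$ can be cut into at most $\nu_n$ intervals whose images by $\gamma_t$ have diameter at most $\delta$.
It is finite by uniform continuity, and non-decreasing in $n$.
Pulling back, we can cut $[m, m+n]$ into at most $\nu_n$ intervals whose images have diameter at most $\theta_m$.
Fix $N$ with $\theta_N \le \delta/2$.
Joining consecutive intervals in pairs we get
$$
\nu_{N+n} \le \nu_N + (\nu_n+1)/2 .
$$
By induction $\nu_n \le 2\nu_N+1$ for all $n$, and so $\diam \gamma_t([m,\infty)) \le (2\nu_N+1)\theta_m$.
Thus $\gamma_t(s)$ converges as $s \to \infty$, uniformly in $t$, and $J(P)$ is a continuous image of the circle.
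\end{proof}

The rest of the proof has three parts.
Lemmas \ref{closing}--\ref{translation} produce cycles with bounded multiplier from iterates that bring a small disk back near itself with comparable size.
They rest on the fact that $P^q$ has at most $(d-1)q$ critical values, a count that is also exploited in \cite{R-L}, \cite{LPS} and \cite{Ge}.
Lemmas \ref{disk}--\ref{noloops} extend this to returns of arbitrary connected sets, with no assumption on distortion.
Finally we show that a polynomial without such returns is shrinking.

Convergence of maps is always locally uniform.
To {\it rescale} a map $F$ at $(x,t)$, where $x, t \in \CC$ and $t \ne 0$, is to replace it by its conjugate $z \mapsto (F(x+tz)-x)/t$.
Two facts will be used repeatedly.
If $P^q$ is injective on a set, then so is $P^j$ for $0 \le j \le q$.
If $H_k$ is univalent on $B(0,R_k)$ and $R_k \to \infty$, then $H_k'/H_k'(0) \to 1$ on $\CC$, by the Koebe distortion theorem.

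\subsection{Rescaling limits}
The first lemma is in the spirit of Epstein's theory of finite type maps \cite{E}.
Its first step follows the usual proof of Rad\'o's theorem.

\begin{lemma}\label{closing}
Let $F_k$ be polynomials that converge on some disk to a non-constant function.
Let $S \subset \CC$ be a countable closed set, and suppose that each compact set disjoint from $S$ contains no critical value of $F_k$ for large $k$.
Then either $F_k$ converges on $\CC$ to an affine map, or there are $m \ge 1$ and fixed points $p_k$ of $F_k^m$ such that $(F_k^m)'(p_k)$ converges to a complex number of modulus greater than $1$.
\end{lemma}
\begin{proof}
Consider the open set of points near which the $F_k$ are uniformly bounded, and let $\Omega$ be its component containing the given disk.
By Vitali's theorem $F_k$ converges on $\Omega$ to a non-constant function $F$.
By the maximum principle $\Omega$ is simply connected.
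By Hurwitz's theorem it is enough to find a repelling cycle of $F$ in $\Omega$, unless $\Omega = \CC$ and $F$ is affine.
Every non-affine entire function has a repelling cycle; in the transcendental case this is Baker's theorem \cite{Ba}.
So we assume $\Omega \ne \CC$.

\step{1} We claim that there are $a \in \partial\Omega - S$, $b \in \CC - S$ and $z_n \in \Omega$ with $z_n \to a$ and $F(z_n) \to b$.

Otherwise all cluster values of $F$ at points of $\partial\Omega - S$ lie in $S \cup \{\infty\}$.
Since $\partial\Omega$ is uncountable there is $a \in \partial\Omega - S$.
Fix $b \notin S$.
Then $H = 1/(F-b)$ is bounded on $\Omega \cap B_0$, for a small disk $B_0$ centered at $a$ and disjoint from $S$.
Let $\{e_j\}_{j \ge 1}$ list the points of the compact set $\{1/(s-b) \mid s \in S \cup \{\infty\}\}$.
Choose $C$ so large that all the terms of
$$
u = \sum_{j \ge 1} 2^{-j} \ln \frac{|H-e_j|}{C}
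$$
are negative on $\Omega \cap B_0$.
The function $u$ is subharmonic there.
It is finite where $H \notin \{e_j\}$, and it tends to $-\infty$ at every point of $B_0 \cap \partial\Omega$.
Extended by $-\infty$, it is subharmonic on $B_0$ and not identically $-\infty$.
So $B_0 - \Omega$ is polar, see \cite{Ra}.
This is impossible: as $\Omega$ is simply connected, $B_0 - \Omega$ contains a non-degenerate continuum.

\step{2} Since $\CC - S$ is connected, there is a simply connected domain $G \Subset \CC - S$ containing $a$ and $b$.
Fix $n$ so large that $F(z_n) \in G$.
Then $F'(z_n) \ne 0$, by Hurwitz's theorem and the hypothesis on $S$.
For large $k$ there is an inverse branch of $F_k$ on $G$ sending $F_k(z_n)$ to $z_n$.
By Koebe's theorem these branches converge, as $k \to \infty$, to a univalent map $g_n$.
The $F_k$ are then uniformly bounded near each point of $g_n(G)$.
Hence $g_n(G) \subset \Omega$, and $F \circ g_n$ is the identity.

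In particular $g_n$ omits $a$, while $g_n(F(z_n)) = z_n \to a$.
By the one-quarter and distortion theorems, $g_n \to a$ on $G$.
So for large $n$ the map $g_n$ sends a small disk about $a$ compactly into itself.
Its attracting fixed point is a repelling fixed point of $F$.
\end{proof}

The next lemma provides the set $S$.
It is a variant of a lemma of Benjamini and Schramm \cite{BS} on finite subsets of the plane.
Dyadic squares are half-open and have side $2^n$ for some $n \in \mathbb{Z}$.
For such a square $Q$ we denote by $\alpha_Q$ the map $z \mapsto x+tz$, $t > 0$, that sends $[0,1)^2$ onto $Q$.

\begin{lemma}\label{count}
Let $X_k \subset \CC$ be finite sets and $\mathcal{Q}_k$ finite non-empty sets of dyadic squares, with $\# X_k \le C \#\mathcal{Q}_k$ for a constant $C \ge 1$.
Then, along a subsequence, there are $Q_k \in \mathcal{Q}_k$ and a countable closed set $S \subset \CC$ such that each compact set disjoint from $S$ is disjoint from $\alpha_{Q_k}^{-1}(X_k)$ for large $k$.
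\end{lemma}
\begin{proof}
Fix $k$, and for $n \ge 1$ put $s_n = Cn(2n+1)^2 2^{n+1}$.
Call a dyadic square {\it $n$-heavy} if it contains at least $s_n$ points of $X_k$.
Call it {\it $n$-split} if it contains two $n$-heavy squares whose side is $2^{-n}$ times its own.

The $n$-heavy squares form a forest under inclusion, and each contains a minimal one.
The minimal ones are disjoint, so there are at most $\#X_k/s_n$ of them.
Hence at most $\#X_k/s_n$ squares have two or more $n$-heavy children.
An $n$-split square contains such a square fewer than $n$ generations below it.
So there are at most $n\#X_k/s_n$ squares that are $n$-split.

For each $n$ discard the squares $Q \in \mathcal{Q}_k$ such that the block of $(2n+1)^2$ squares of the same size centered at $Q$ includes an $n$-split one.
This discards at most $\sum_{n \ge 1} 2^{-n-1}\#\mathcal{Q}_k < \#\mathcal{Q}_k$ squares.
Let $Q_k$ be a remaining one.

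Pass to a subsequence such that, for each dyadic square $Q$ of side $1$, the sets $Q \cap \alpha_{Q_k}^{-1}(X_k)$ converge in the Hausdorff sense to a compact set $S_Q$, possibly empty.
For all $n$ large in terms of $Q$, each of these sets is covered by a closed square of side $2^{-n}$ and at most $4^n s_n$ points.
The same then holds for $S_Q$, so $S_Q$ has at most one accumulation point.
We take for $S$ the locally finite union of the $S_Q$.
\end{proof}

Lemma \ref{closing} gives no cycle when the limit is a translation.
In that case we will move to a place where the iterate is no longer very close to a translation.
The following lemma says that this can be done without creating much closer returns.
The coordinate used in its proof is the approximate Fatou coordinate familiar from parabolic implosion.

\begin{lemma}\label{transport}
There are universal constants $R > 100$ and $\e \in (0,1/100)$ with the following property.
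Let $q \ge 1$ and $v(z) = P^q(z)-z$.
Suppose that $v(x) \ne 0$, that $|v'| < \e$ on $B(x,3R|v(x)|)$, and that $|P^j(x)-x| \ge |v(x)|$ for $0<j<q$.
Then there is a point $y$ with $v(y) \ne 0$ such that:
\begin{enumerate}
\item $|v'| < \e$ on $B(y,R|v(y)|/2)$, and $|v'| = \e$ at some point of $B(y,2R|v(y)|)$;
\item $|P^j(y)-y| > |v(y)|/2$ for $0<j<q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R = L^3$ and $\e = L^{-6}$, where $L$ is a large universal constant.
The implied constants below are universal and independent of $L$.
Write $F = P^q$.

\step{1} Let $\Phi$ solve $\Phi' = v \circ \Phi$, $\Phi(0) = x$, in complex time; its derivative never vanishes.
Let $B(0,T)$ be the largest disk on which $\Phi$ is defined and takes values in the bounded set $\{|v'| < \e\}$.
By Liouville's theorem $T < \infty$.
Being a bounded solution, $\Phi$ extends to a neighborhood of $\ov{B}(0,T)$.
So $|v'(\Phi(w^*))| = \e$ for some $w^*$ with $|w^*| = T$.
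As $\Phi''/\Phi' = v' \circ \Phi$, we have
\begin{equation}\label{flat}
\Phi'(w')/\Phi'(w) = 1+O(\e|w-w'|)
\quad \text{for } w,w' \in \ov{B}(0,T), \ |w-w'| \le R .
\end{equation}
Therefore $T > R$, since otherwise $\Phi(w^*) \in B(x,3R|v(x)|)$.
For $|w| \le T-R$, $z = \Phi(w)$ and $0 < r \le R$, the estimate \eqref{flat} also gives
$$
B(z,R|v(z)|/2) \subset \Phi(B(w,R)), \qquad \Phi(\ov{B}(w,r)) \subset B(z,2r|v(z)|).
$$
So part 1 holds for $y = \Phi(w_1)$, where $w_1 = (1-R/T)w^*$.

Suppose that part 2 fails for $H = P^j$, and put $u = (H \circ \Phi - \Phi)/\Phi'$.
Then $|u(w_1)| \le 1/2$, whereas $|u(0)| \ge 1$ by hypothesis.

\step{2} If $|w| \le T-R$ and $|u(w)| \le 1$, then $|u| \le 2$ on $B(w,L)$.

To see this, rescale $F$ and $H$ at $(\Phi(w),\Phi'(w))$.
Then $F(0) = 1$, $|H(0)| \le 1$, and $|F'-1| < \e$ on $B(0,R/2)$.
On this disk $F$, and hence $H$, is univalent.
Since $F$ and $H$ commute,
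$$
H(1)-H(0) = F(H(0))-H(0) = 1+O(\e).
$$
By Koebe's theorem $H' = 1+O(L^{-2})$ on $B(0,2L)$.
So on this disk $H(z)-z = H(0)+O(1/L)$ and $F(z)-z = 1+O(1/L)$.
The values of $u$ on $B(w,L)$ are values of the quotient of these two functions.

\step{3} If $|u| \le 1$ on a closed disk $\Delta \subset \ov{B}(0,T-R)$, then the oscillation of $u$ on $\Delta$ is at most $1/4$.

Let $\Delta^+$ be the open $L$-neighborhood of $\Delta$; there $|u| \le 2$.
For $w \in \Delta^+$, by \eqref{flat}, the map $\Phi$ is univalent on $B(w,10)$ and $\Phi(w+\zeta) = \Phi(w)+\Phi'(w)\zeta(1+O(\e))$ for $|\zeta| < 10$.
So there are holomorphic functions $\phi,\kappa : \Delta^+ \to B(0,3)$ with
$$
F(\Phi(w)) = \Phi(w+\phi(w)), \qquad H(\Phi(w)) = \Phi(w+\kappa(w)),
$$
and they satisfy $\phi = 1+O(\e)$ and $\kappa = u+O(\e)$.
For $w \in \Delta$ the relation $H \circ F = F \circ H$ becomes
$$
\kappa(w+\phi(w))-\kappa(w) = \phi(w+\kappa(w))-\phi(w).
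$$
Put $\sigma = \dist(w,\partial\Delta^+) \ge L$.
By Cauchy's estimates $\kappa''$ and $\phi''$ are $O(\sigma^{-2})$ on $B(w,3)$.
Taylor's formula then gives $\kappa'\phi-\phi'\kappa = O(\sigma^{-2})$ at $w$, and so $(\kappa/\phi)'(w) = O(\sigma^{-2})$.
Integrating along the radii of $\Delta$, we see that the oscillation of $\kappa/\phi$ on $\Delta$ is $O(1/L)$.
The same follows for $u$.

\step{4} For $0 \le t \le 1$ the disk $\Delta_t = \ov{B}((1-t)w_1,t|w_1|)$ contains $w_1$ and lies in $\ov{B}(0,T-R)$.
The maximum of $|u|$ on $\Delta_t$ is continuous in $t$ and is at most $1/2$ for $t = 0$.
By step 3 it never belongs to $(3/4,1]$.
Thus $|u(0)| \le 3/4$, a contradiction.
\end{proof}

To get a constant depending only on $d$ we work with sequences of polynomials.
Consider polynomials $P_k$ of degree $d$ and integers $N_k \ge 1$, where $k$ runs through an infinite set of positive integers.
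We call this sequence {\it admissible} if the following holds.

\smallskip
\noindent {\it If $n \ge N_k$, $P_k^n(p) = p$ and $|(P_k^n)'(p)| \le k$, then $p$ is not repelling and its minimal period is at most $n/k$.}
\smallskip

\noindent Admissibility is preserved by passing to a subsequence and by rescaling each $P_k$.

\begin{lemma}\label{return}
Let $(P_k,N_k)$ be admissible and $q_k \ge N_k$.
Suppose that inverse branches $g_k$ of $P_k^{q_k}$ on a domain $G$ converge to a univalent map $g$, and that $g(G) \cap G \ne \emptyset$.
Then, along a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] $P_k^{q_k}$ converges on $\CC$ to a map $z \mapsto z+b$, with $b \in \CC$.
\item[(b)] There are $0<j_k<q_k$ such that $P_k^{j_k}$ converges on $G$ to the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
We write $P$ and $q$ for $P_k$ and $q_k$, and pass to subsequences freely.
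Fix $z_0 \in G$ with $g(z_0) \in G$.
For $1 \le i \le q$ the map $h_i = P^{q-i} \circ g_k$ is an inverse branch of $P^i$ on $G$.
Let $Q(i)$ be the dyadic square containing $h_i(z_0)$ whose side lies in $(|h_i'(z_0)|/2, |h_i'(z_0)|]$.
The maps $\widehat{h}_i = \alpha_{Q(i)}^{-1} \circ h_i$ belong to the compact family of univalent maps $h : G \to \CC$ with $h(z_0) \in [0,1]^2$ and $1 \le |h'(z_0)| \le 2$.
Let $\mu_k$ be the largest number of indices $i$ having the same square.

\step{1} Suppose that $\mu_k \to \infty$.
By compactness we can choose $i<i'$, depending on $k$, so that $Q(i) = Q(i')$ and $\widehat{h}_i$, $\widehat{h}_{i'}$ have the same limit.
Then $h_i^{-1} \circ h_{i'}$ converges on $G$ to the identity.
This map equals $P^i \circ h_{i'} = h_{i'-i}$, an inverse branch of $P^{i'-i}$.
So (b) holds.

\step{2} Suppose now that $\mu_k$ is bounded.
There are at least $q/\mu_k$ distinct squares $Q(i)$ and at most $(d-1)q$ critical values of $P^q$.
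Let $Q(i)$, $i = i(k)$, be the square given by Lemma \ref{count}, and put $\alpha = \alpha_{Q(i)}$ and $F_k = \alpha^{-1} \circ P^q \circ \alpha$.
We may assume that $\widehat{h}_i \to h$.
Near $z_0$ we have $P^q \circ h_i \circ g_k = h_i$, so $F_k$ converges to $h \circ g^{-1} \circ h^{-1}$ near $h(g(z_0))$.
Thus Lemma \ref{closing} applies.
Its second alternative is excluded by admissibility, so $F_k$ converges on $\CC$ to a non-constant affine map.

It follows that $F_k$, and hence $\beta_k = P^i \circ \alpha$, is univalent on disks exhausting $\CC$.
Since $\beta_k \to h^{-1}$ on $h(G)$, the maps $\beta_k$ converge on $\CC$ to a non-constant affine map.
From $P^q \circ \beta_k = \beta_k \circ F_k$ we conclude that $P^q$ converges on $\CC$ to a map $z \mapsto \lambda z+b$ with $\lambda \ne 0$.

\step{3} It remains to show that $\lambda = 1$.
Otherwise $P^q$ has a fixed point $p_k$, bounded in $k$, with $(P^q)'(p_k) \to \lambda$.
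By admissibility its minimal period $\ell$ is at most $q/k$.
For integers $0 \le t < q/\ell$ the maps $P^{t\ell}$ fix $p_k$, with a derivative whose modulus is between $1$ and $|(P^q)'(p_k)|$.
They are univalent wherever $P^q$ is.
As $h_{q-t\ell} = P^{t\ell} \circ g_k$, Koebe's theorem bounds $|h_{q-t\ell}(z_0)|$ and $|h_{q-t\ell}'(z_0)|^{\pm 1}$ independently of $k$ and $t$.
So at least $k$ indices share a bounded number of squares, contrary to the boundedness of $\mu_k$.
\end{proof}

\begin{lemma}\label{translation}
Let $(P_k,N_k)$ be admissible, with $0$ not periodic for $P_k$.
Suppose that $P_k^{j_k}$ converges on $\CC$ to $z \mapsto z+1$, for some $j_k \ge 1$.
Let $q_k$ minimize $|P_k^q(0)|$ over $1 \le q \le j_k$.
Then $(P_k^{q_k})'(0) \to 1$, and $q_k < N_k$ for large $k$.
\end{lemma}
\begin{proof}
Put $F_k = P_k^{j_k}$ and $H_k = P_k^{q_k}$.
The maps $H_k$ are univalent on disks exhausting $\CC$, and $H_k(0)$ is bounded.
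Moreover $F_k(0) \to 1$ and
$$
H_k(F_k(0))-H_k(0) = F_k(H_k(0))-H_k(0) \to 1 .
$$
Hence $H_k' \to 1$ on $\CC$.

So for large $k$ Lemma \ref{transport} applies to $P_k$, with $q = q_k$ and $x = 0$.
Rescale $P_k$ at $(y,v(y))$.
Now $P_k^{q_k}(0) = 1$ and $|(P_k^{q_k})'-1| < \e$ on $B(0,R/2)$.
Thus $P_k^{q_k}$ has an inverse branch on $G = B(0,2)$ sending $1$ to $0$, and these branches have univalent limits along subsequences.
If $q_k \ge N_k$ infinitely often, then Lemma \ref{return} applies.
But (a) contradicts part 1 of Lemma \ref{transport}, and (b) contradicts part 2.
\end{proof}

\subsection{Loops}
Let a closed set $U \subset \CC$ be given; later it will be a neighborhood of the cycles with small multiplier.
For a bounded set $E$ with more than one point put
$$
\rho(E) = \min\{1,\dist(E,U)\}, \qquad \|E\| = \frac{\diam E}{\rho(E)} \in (0,\infty].
$$
Note that $\|E\| \ge \diam E$, and that $\|E\| \le \|E'\|$ if $E \subset E'$.

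A {\it chain} is a sequence $E_0,\dots,E_q$ of bounded connected sets, each with more than one point, such that $P(E_{i+1}) \subset E_i$.
It is a {\it loop} if $q \ge 1$, $\|E_0\| < \infty$,
$$
E_0 \cap E_q \ne \emptyset \quad \text{and} \quad \|E_i\| \ge \|E_0\|/10 \ \text{ for } 0 \le i \le q .
$$
The {\it weight} of the loop is $q\|E_0\|^A$, where $A = 2d+1$.

The {\it enlargement} of a chain at a point $x \in E_0$ is the chain $W_0,\dots,W_q$, where $W_0 = B(x,2\diam E_0)$ and $W_i$ is the component of $P^{-i}(W_0)$ containing $E_i$.
Each $W_i$ is simply connected, by the maximum principle.
Since $\rho(W_0) \ge \rho(E_0)-2\diam E_0$, we have
\begin{equation}\label{five}
\|W_0\| \le 5\|E_0\| \quad \text{if } \|E_0\| \le 1/10 .
\end{equation}

The following distortion lemma is well known, cf. \cite{CJY}.

\begin{lemma}\label{disk}
For every $D \ge 1$ there is $c(D) > 0$ such that, if $P^i : W_i \to W_0$ has degree at most $D$, then $B(z,c(D)\diam E_i) \subset W_i$ for every $z \in E_i$.
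\end{lemma}
\begin{proof}
Identify $W_i$ conformally, and $W_0$ affinely, with the unit disk $\DD$.
Then $P^i$ is a Blaschke product of degree at most $D$, whose modulus is at most $1/2$ on $E_i$.
At each point of $E_i$ some factor has modulus at most $2^{-1/D}$.
So $E_i$ is covered by $D$ hyperbolic disks whose radius depends only on $D$.
Being connected, it has bounded hyperbolic diameter in $W_i$, and the lemma follows from Koebe's theorem.
\end{proof}

The enlargement of a loop may have very large degree.
We show next that this does not happen for a shortest loop.

\begin{lemma}\label{shortest}
There is $D = D(d)$ with the following property.
Let $\eta \le 10^{-A}$, and let $E_0,\dots,E_q$ be a loop with $q$ minimal among the loops of weight at most $\eta$.
Then, for any enlargement of this loop, $P^q : W_q \to W_0$ has degree at most $D$.
\end{lemma}
\begin{proof}
We have $\|E_0\| \le 1/10$, so \eqref{five} gives
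\begin{equation}\label{fifty}
\|W_i\| \ge \|E_i\| \ge \|W_0\|/50 \quad \text{for } 0 \le i \le q .
\end{equation}
Suppose that a critical point $c$ of $P$ belongs to $W_{k_0}$, $W_{k_1}$ and $W_{k_2}$, where $k_0<k_1<k_2$ and $k_2-k_0 \le 5^{-A}q$.
For $t \in \{0,1\}$ and $0 \le m \le k_t$, the sets $W_m$ and $W_{m+k_{t+1}-k_t}$ intersect, because both contain $P^{k_t-m}(c)$.
So either $W_0,\dots,W_{k_1-k_0}$ is a loop, or $\|W_m\| < \|W_0\|/10$ for some $m \le k_1-k_0$.
In the second case $W_m,\dots,W_{m+k_2-k_1}$ is a loop, by \eqref{fifty}.

In both cases we have a loop of length at most $5^{-A}q$ whose first set $W$ satisfies $\|W\| \le 5\|E_0\|$.
Its weight is at most $\eta$, contrary to the minimality of $q$.
Hence each critical point belongs to at most $2 \cdot 5^A$ of the sets $W_1,\dots,W_q$.
As $P : W_i \to W_{i-1}$ is univalent when $W_i$ contains no critical point, we can take $D = d^{2(d-1)5^A}$.
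\end{proof}

We can now define the constant of the theorem.

\begin{lemma}\label{noloops}
There is $M(d) > 1$ with the following property.
Let $P$ have degree $d$, and suppose that the set $\Sigma$ of its periodic points with multiplier of modulus at most $M(d)$ is finite.
Then:
\begin{enumerate}
\item $P$ has no irrationally indifferent cycle;
\item for every closed neighborhood $U$ of $\Sigma$, the weights of the loops are bounded below by a positive constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise, for each integer $k \ge 2$ there is a counterexample $P_k$ to the statement with the constant $k$.
Let $\Sigma_k$ be its finite set.
A fixed point $p$ of $P_k^n$ with $|(P_k^n)'(p)| \le k$ belongs to $\Sigma_k$.
So we can choose $N_k$ large enough that $(P_k,N_k)$ is admissible.

\step{1} Suppose that for infinitely many $k$ there is an irrationally indifferent periodic point $p$ of $P_k$, of minimal period $\ell$ and multiplier $\lambda$.
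Choose $m \ge N_k$ such that $|\lambda^m-1|$ is smaller than $k^{-2}$ and than $|\lambda^i-1|$ for all $0<i<m$.
Put $j_k = m\ell$.
For $x \ne p$ close to $p$ we have
$$
|P_k^i(x)-x| > |P_k^{j_k}(x)-x| \quad \text{for } 0<i<j_k .
$$
As $x \to p$, the rescaling of $P_k^{j_k}$ at $(x,P_k^{j_k}(x)-x)$ converges to $z \mapsto \lambda^m z+1$.
Choose a non-periodic $x$ so close to $p$ that this rescaling is within $2/k$ of $z+1$ on $B(0,k)$.
After rescaling $P_k$, Lemma \ref{translation} applies with $q_k = j_k \ge N_k$, a contradiction.

\step{2} So for all large $k$ there is a closed neighborhood $U$ of $\Sigma_k$ for which $P_k$ has loops of arbitrarily small weight.
Fix such a $k$.
Consider the loops of Lemma \ref{shortest} as $\eta \to 0$, each enlarged at a point $x \in E_0 \cap E_q$, and put $s = \diam E_0$.
Then $s \to 0$ and $|P_k^q(x)-x| \le s$, so the points $x$ stay bounded.
They lie outside $U$, so they accumulate at a point $x^* \notin \Sigma_k$.

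Take a neighborhood $O$ of $x^*$, disjoint from $\Sigma_k$, such that for each $1 \le j \le N_k$ either $P_k^j(O) \cap O = \emptyset$ or $|(P_k^j)'| > k$ on $O$.
Choose one of our loops with $B(x,ks) \subset O$, and call its length $q_k = q$.
We have $\diam E_q \ge s/20$.
Indeed, if $\diam E_q \le s$ then $\rho(E_q) \ge \rho(E_0)-s \ge \rho(E_0)/2$, while $\|E_q\| \ge \|E_0\|/10$.

Rescale $P_k$ at $(x,s)$.
Using Lemmas \ref{disk} and \ref{shortest} we obtain the following.
\begin{enumerate}
\item[(i)] $B(0,k)$ contains no attracting periodic point of $P_k$.
If $1 \le j \le N_k$ and both $z$ and $P_k^j(z)$ lie in $B(0,k)$, then $|(P_k^j)'(z)| > k$.
\item[(ii)] $|P_k^{q_k}(0)| \le 1$, and there is a simply connected domain $\Omega_k \supset B(0,c(D)/20)$ such that $P_k^{q_k} : \Omega_k \to B(0,2)$ is proper of degree at most $D$.
\end{enumerate}

\step{3} Now let $k \to \infty$, passing to subsequences as needed.
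The domain $\Omega_k$ does not contain $B(0,3)$, for otherwise $P_k^{q_k}$ would have an attracting fixed point in $B(0,2)$.
So Riemann maps $\varphi_k : \DD \to \Omega_k$ with $\varphi_k(0) = 0$ converge to a univalent map.
The Blaschke products $\frac12 P_k^{q_k} \circ \varphi_k$ have degree at most $D$, so they converge to a finite Blaschke product.
It has modulus at most $1/2$ at $0$, so it is not constant.
Thus $P_k^{q_k}$ converges near $0$ to a non-constant function $F$.
In particular $(P_k^{q_k})'(0)$ is bounded, and by (i) we have $q_k > N_k$ for large $k$.

The critical values of $P_k^{q_k}|_{\Omega_k}$ converge to a finite set $Z$.
Choose $z_1$ near $0$ such that $F'(z_1) \ne 0$ and $z_1, F(z_1) \in B(0,2)-Z$.
Let $G \Subset B(0,2)-Z$ be a simply connected domain containing both points.
The inverse branches of $P_k^{q_k}$ on $G$ sending $P_k^{q_k}(z_1)$ to $z_1$ converge to a univalent map $g$, and $z_1 \in g(G) \cap G$.
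By Lemma \ref{return} there are $j_k \ge 1$ such that $P_k^{j_k}$ converges either on $\CC$ to a map $z \mapsto z+b$, or on $G$ to the identity.

\step{4} Choose $z_2 \in G$ that is periodic for no $P_k$, and put $t_k = P_k^{j_k}(z_2)-z_2$.
The sequence $t_k$ is bounded, and it tends to $0$ in the second case.
So in both cases the rescalings of $P_k^{j_k}$ at $(z_2,t_k)$ converge on $\CC$ to $z \mapsto z+1$.
By Lemma \ref{translation}, for large $k$ there is $1 \le n_k < N_k$ such that
$$
|P_k^{n_k}(z_2)-z_2| \le |t_k| \quad \text{and} \quad (P_k^{n_k})'(z_2) \to 1 .
$$
This contradicts (i).
\end{proof}

\subsection{Shrinking}
From now on $P$ satisfies the hypothesis of Theorem \ref{main}, with the constant of Lemma \ref{noloops}.
So $\Sigma$ is finite, and each of its points is attracting, repelling or parabolic.
Fix $R_0$, and hence $Y$.
Constants may now depend on $P$ and $R_0$.
For a small $\tau \in (0,1)$ put
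$$
U = \bigcup_{a \in \Sigma} \ov{B}(a,\tau), \qquad V = \bigcup_{a \in \Sigma} B(a,2\tau).
$$

\begin{lemma}\label{local}
If $\tau$ is small enough, there are $C_1 > 0$ and a sequence $\e_n \to 0$ such that every chain $E_0,\dots,E_n$ contained in $Y \cap V$ satisfies
$$
\diam E_n \le \min\{C_1 \diam E_0, \e_n\}.
$$
\end{lemma}
\begin{proof}
Let $F = P^\ell$ be an iterate that fixes each point of $\Sigma$ and has derivative $1$ at the parabolic ones.
For small $\tau$ the disks $\ov{B}(a,2\tau)$ are disjoint, the image of each by $F$ meets no other, and those centered at attracting points are disjoint from $Y$.
On the remaining ones $P,\dots,P^\ell$ are bi-Lipschitz.
So it is enough to bound $\diam E$ for a connected set $E$ such that $E,F(E),\dots,F^t(E)$ lie in $Y_a = Y \cap \ov{B}(a,2\tau)$, where $a$ is repelling or parabolic.

If $a$ is repelling, then $F$ expands distances on $Y_a$ by a definite factor, and both bounds follow.

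If $a$ is parabolic, write $F(z) = z+b(z-a)^{p+1}+\cdots$ with $b \ne 0$.
By the flower theorem $Y_a$ lies in the union of the $p$ closed sectors of radius $2\tau$ given by $|\arg(b(z-a)^p)| \le \pi/4$.
These sectors are convex and meet only at $a$.
On them $\operatorname{Re} F' \ge 1$, and $|F(z)-a| > |z-a|$ for $z \ne a$.
If $a \in E$, then $\diam F^t(E) \ge \sup_{z \in E}|z-a| \ge \frac12 \diam E$.
If $a \notin E$, then each of the sets $F^i(E)$ lies in a single sector, so $\diam F^t(E) \ge \diam E$.
Finally $|F(z)-a|-|z-a|$ has a positive lower bound on each compact subset of $Y_a-\{a\}$.
So $\sup_{z \in E}|z-a| \to 0$ as $t \to \infty$, uniformly in $E$.
\end{proof}

Fix such a $\tau$.
Given a chain contained in $Y$, call the index $i$ {\it free} if $E_i \not\subset V$.
Then
\begin{equation}\label{free}
\|E_i\| \le 2\tau^{-1}\diam E_i \quad \text{if $i$ is free and } \diam E_i \le \tau/2 .
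\end{equation}
The preimage by $P$ of a disk of radius $s$ is covered by $d$ disks of radius $O(s^{1/d})$.
So $\diam E_{i+1} = O((\diam E_i)^{1/d})$.
Together with Lemma \ref{local} this gives a constant $C_2$ such that, for $i \le j$,
\begin{equation}\label{holder}
\diam E_j \le C_2 (\diam E_i)^{1/d}
\quad \text{if $[i,j)$ or $(i,j]$ contains no free index.}
\end{equation}

\begin{lemma}\label{key}
There are $r_0 \in (0,1/10]$, $C_3 > 0$ and a non-decreasing function $\omega$, with $\omega(r) \to 0$ as $r \to 0$, such that the following holds.
Let $E_0,\dots,E_n$ be a chain contained in $Y$, with $n$ free.
Suppose that $r = \|E_0\| \le r_0$ and that $\|E_i\| \ge r/2$ for all $i$.
Then
$$
n \le C_3 r^{-2d} \quad \text{and} \quad \diam E_n \le \omega(r).
$$
\end{lemma}
\begin{proof}
By \eqref{free} we have $\diam E_j \ge \tau r/4$ for every free $j$.
Applying \eqref{holder} with $j$ the first free index such that $j \ge i$, we get $\diam E_i \ge (\tau r/4C_2)^d$ for all $i$.

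Let $W_0,\dots,W_n$ be an enlargement of the chain, and let $m \le n$ be maximal such that $W_0,\dots,W_m$ are pairwise disjoint.
Each critical point belongs to at most one of these sets, so $P^i : W_i \to W_0$ has degree at most $d^{d-1}$ for $i \le m$.
By Lemma \ref{disk} each of them contains a disk centered in $Y$ whose radius is a fixed multiple of $r^d$.
Comparing areas we get $m+1 \le C_3 r^{-2d}$.

Suppose that $m<n$.
Then $W_{m+1}$ meets $W_i$ for some $i \le m$, and so $W_q$ meets $W_0$ for $q = m+1-i$.
By \eqref{five} we have $\|W_j\| \ge r/2 \ge \|W_0\|/10$ for all $j$.
Thus $W_0,\dots,W_q$ is a loop of weight at most $C_3 r^{-2d}(5r)^A = 5^A C_3 r$.
For small $r_0$ this contradicts Lemma \ref{noloops}.
Hence $m = n$, which proves the first bound.

It also follows that $P^n$ maps a disk of radius $c(d^{d-1})\diam E_n$ centered in $Y$ into $W_0$, and $\diam W_0 \le 4r$.
So for the second bound it is enough to check that, for each $\sigma > 0$, the forward images of the disks of radius $\sigma$ centered in $Y$ have diameters bounded away from $0$.
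Since $Y$ is a compact subset of the closure of $\CC-K(P)$, each such disk contains one of finitely many fixed disks in $\CC-K(P)$.
The Green function of $K(P)$ is not constant on any of these, so the diameters of their forward images tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{noloops} there are no irrationally indifferent cycles.
In the first two steps we show that $P$ is shrinking; all chains there are contained in $Y$.

\step{1} For every $\sigma > 0$ there is $\delta(\sigma) > 0$ such that every chain $E_0,\dots,E_n$ with $\diam E_0 \le \delta(\sigma)$ satisfies $\diam E_n \le \sigma$.

Indeed, let $s = \diam E_0$ be small.
If no index is free, then $\diam E_n \le C_1 s$.
Otherwise let $i_0$ and $i_1$ be the first and last free indices.
By \eqref{holder} and \eqref{free} we have $\|E_{i_0}\| \le r$, where $r = 2\tau^{-1}C_2 s^{1/d}$.
Choose $m \in [i_0,i_1]$ for which $\|E_m\|$ is minimal.
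Lemma \ref{key}, applied to $E_m,\dots,E_{i_1}$, gives $\diam E_{i_1} \le \omega(r)$.
By \eqref{holder} we get $\diam E_n \le C_2\,\omega(r)^{1/d}$, which tends to $0$ with $s$.

\step{2} Put $\delta = \delta(\tau r_0/2)$.
Let $\sigma > 0$, and consider a chain with $\diam E_0 \le \delta$ and $\diam E_n > \sigma$.
We bound $n$ in terms of $\sigma$.

By step 1 we have $\delta(\sigma) < \diam E_i \le \tau r_0/2$ for all $i$.
So $\|E_i\| > \delta(\sigma)$ for all $i$, and $\|E_i\| \le r_0$ for free $i$.
By Lemma \ref{local} any run of consecutive indices that are not free has length at most some $\ell(\sigma)$.
We may therefore assume that there is a first free index $m_0 \le \ell(\sigma)$.

Define $m_{t+1}$, when it exists, as the first index after $m_t$ with $\|E_{m_{t+1}}\| < \|E_{m_t}\|/2$.
This cuts $[m_0,n]$ into at most $1+\log_2(r_0/\delta(\sigma))$ blocks, each starting at some $m_t$.
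By Lemma \ref{key} every free index in a block is within $C_3\delta(\sigma)^{-2d}$ of its start.
So each block has length at most $C_3\delta(\sigma)^{-2d}+\ell(\sigma)+1$, and $n$ is bounded.

Applied to the chains $E_i = P^{n-i}(E)$, this shows that $\theta_n \to 0$.
Thus $P$ is shrinking, and by Lemma \ref{lc} its Julia set is locally connected if it is connected.

\step{3} Let $J' \subset J(P)$ be the connected Julia set of a polynomial-like restriction of $P^p$, of degree less than an integer $L$.
We show that $\theta_p \ge \delta/2L$.
This bounds $p$ in terms of $L$, so $P$ is not infinitely renormalizable.

Since $P^p(J') = J'$ and $\theta_n \to 0$, we have $\diam J' > \delta$.
Suppose that $\theta_p < \delta/2L$.
A continuum in $J'$ of diameter greater than $\delta$ crosses $L$ parallel closed strips of width $\delta/2L$, at mutual distance at least $\delta/2L$.
In each strip it has a subcontinuum of diameter at least $\delta/2L$, and the image of this subcontinuum by $P^p$ again has diameter greater than $\delta$.
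Repeating the construction we obtain, for every $n$, a set of $L^n$ points of $J'$ that is $(n,\delta/2L)$-separated for $P^p$.
So the topological entropy of $P^p$ on $J'$ is at least $\ln L$.
But by the straightening theorem \cite{DH} this map is conjugate to a polynomial of degree less than $L$ on its Julia set, whose entropy is the logarithm of the degree \cite{Ly}.
This contradiction ends the proof.
\end{proof}

\end{document}
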